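\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\Tm}{\Theta_0^{[2]}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
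\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The 3D magnetic Neumann Laplacian to all orders]{The low-lying spectrum of the 3D Neumann Laplacian with constant magnetic field, to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the semiclassical Neumann Laplacian with constant magnetic field on a smooth bounded domain of $\R^3$. Assuming only that the normal component of the field vanishes transversally, we show that all the eigenvalues below $\Theta_0h+\Lambda h^{4/3}$, for any $\Lambda$, are given modulo $\OO(h^\infty)$ by scalar pseudodifferential operators on the apparent contour. This removes the genericity hypothesis from a theorem of H\'erau and Raymond, continues their expansion to all orders, and gives the coefficient of $h^{3/2}$ in closed form. For an arbitrary smooth domain, we prove the two-term asymptotics with the sharp remainder $\OO(h^{3/2})$, as well as strong diamagnetism. The latter answers a question of Fournais and Persson.
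\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and outward unit normal $\nn=(n_1,n_2,n_3)$. Given a smooth potential $\A$ on $\overline\Omega$ with $\nabla\times\A=\ee_3$, let $\mathscr L_h=(-ih\nabla-\A)^2$ be the self-adjoint operator defined by the form
\[\mathscr Q_h(\psi)=\int_\Omega|(-ih\nabla-\A)\psi|^2\dd x\,,\qquad\psi\in H^1(\Omega)\,.\]
We study its eigenvalues $\lambda_1(h)\leq\lambda_2(h)\leq\dots$ as $h\to0$. For the background and the link with superconductivity, see \cite{FH10,Ray}. Throughout, $D=-i\partial$ and
\[\hbar=h^{\frac16}\,,\qquad\eps=\hbar^2=h^{\frac13}\,.\]

\subsection{On the results of Helffer--Morame and H\'erau--Raymond}
Two model operators govern the problem. The de Gennes operator is $\mathfrak h_\xi=D_\tau^2+(\xi-\tau)^2$ on $\R_+$, with Neumann condition. Its lowest eigenvalue $\mu(\xi)$ has a unique minimum $\Theta_0=\mu(\xi_0)\in(\frac12,1)$, which is non-degenerate and is not approached at infinity. We set $\alpha_0=\frac12\mu''(\xi_0)$. The positive normalized ground state $u$ of $\mathfrak h_{\xi_0}$ satisfies
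\begin{equation}\label{eq.moments}
\int(\tau-\xi_0)u^2=0\,,\qquad\int(\tau-\xi_0)^2u^2=\frac{\Theta_0}2\,,\qquad\int(\tau-\xi_0)^3u^2=\frac{u(0)^2}6\,.
\end{equation}
See \cite[Section 3.2]{FH10} for these facts. The Montgomery operator is $D_x^2+(\xi-\frac{x^2}2)^2$ on $\R$. Its eigenvalues $\nu_1(\xi)<\nu_2(\xi)<\dots$ are analytic and tend to $+\infty$ as $|\xi|\to\infty$. The first one has a unique minimum $\Tm=\nu_1(\zeta_0)$, which is non-degenerate \cite{H10}.

The low-lying eigenfunctions concentrate on the apparent contour
\[\Gamma=\{y\in\partial\Omega:n_3(y)=0\}\,.\]
Let $W=\dd\nn$ be the Weingarten map and $\mm=\nn\times\ee_3$. On $\Gamma$, we define
\[\kappa_\parallel=\langle W\ee_3,\ee_3\rangle\,,\qquad\kappa_\perp=\langle W\mm,\mm\rangle\,,\qquad K=\alpha_0^{\frac13}\big(\kappa_\parallel^2+\alpha_0\langle W\ee_3,\mm\rangle^2\big)^{\frac13}\,,\]
and $K_{\min}=\min_\Gamma K$.

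\begin{assumption}\label{hyp}
The differential of $n_3:\partial\Omega\to\R$ does not vanish on $\Gamma$.
\end{assumption}

This holds, for instance, when the Gauss curvature is positive. It makes $\Gamma$ a finite union of closed curves. Let $r$ be the geodesic distance to $\Gamma$ in $\partial\Omega$, with the sign of $n_3$. Let $s$ be the arc length on $\Gamma$, oriented so that $(\partial_r,\partial_s,\nn)$ is direct. On $\Gamma$, we write
\[\ee_3=\cos\phi\,\partial_r+\sin\phi\,\partial_s\,,\qquad\beta=\partial_rn_3>0\,,\qquad E=\alpha_0\sin^2\phi+\cos^2\phi\,.\]
Then $\mm=-\sin\phi\,\partial_r+\cos\phi\,\partial_s$ and $W\ee_3=\beta\partial_r$. Hence $\kappa_\parallel=\beta\cos\phi$ and $K=(\alpha_0\beta^2E)^{1/3}$. We introduce the band functions
\begin{equation}\label{eq.bj0}
b_{j,0}(s,\sigma)=K(s)\,\nu_j\Big(\frac\sigma{\omega(s)}\Big)\,,\qquad\omega=\Big(\frac{\beta E^2}{\alpha_0}\Big)^{\frac13}\,,\qquad(s,\sigma)\in\Gamma\times\R\,.
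\end{equation}

Under Assumption \ref{hyp}, and when $\ee_3$ is tangent to $\Gamma$ at finitely many points, Helffer and Morame \cite{HM04} proved that
\begin{equation}\label{eq.HM}
\lambda_1(h)=\Theta_0h+K_{\min}\Tm h^{\frac43}+o(h^{\frac43})\,.
\end{equation}
The upper bound is also due to Pan \cite{P04}. H\'erau and Raymond reached the scale of the spectral gaps with a further hypothesis.

\begin{theorem}[\cite{HR}]\label{thm.HR}
Suppose that Assumption \ref{hyp} holds and that $K$ has a unique minimum, which is non-degenerate. Let $\varpi^2$ be the Hessian determinant of $b_{1,0}$ at its minimum, with $\varpi>0$. There are $d_0,d_1\in\R$ such that, for each $n\geq1$,
\[\lambda_n(h)=\Theta_0h+K_{\min}\Tm h^{\frac43}+d_0h^{\frac32}+\big(d_1+(n-\tfrac12)\varpi\big)h^{\frac53}+o(h^{\frac53})\,.\]
\end{theorem}

The hypothesis on $K$ excludes every centrally symmetric domain, in particular every ellipsoid. For the ball, Fournais and Persson \cite{FP11} separated variables and expanded $\lambda_1(h)$ up to an oscillating term of order $h^2$.

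\subsection{Main result: a complete reduction to the contour}
For a locally constant real function $\Phi$ on $\Gamma$, let $\mathcal H(\Phi)$ be the direct sum, over the components $\Gamma'$ of $\Gamma$, of the spaces
\[\{f\in L^2_{\rm loc}(\R):f(s+|\Gamma'|)=e^{-i\Phi}f(s)\}\,,\]
with the $L^2$ norm over a period. The flux that matters is given on $\Gamma'$ by
\[\Phi_h=h^{-1}\oint_{\Gamma'}\A\cdot\dd x+h^{-\frac12}\xi_0\int_{\Gamma'}\cos\phi\,\dd s\,.\]
We denote by $\Op(a)=a^{\rm W}(s,\eps D_s)$ the Weyl quantization, acting on $\mathcal H(\Phi_h)$, of a symbol $a$ on $\Gamma\times\R$. The class $S(1)$ consists of the symbols that are bounded with all their derivatives, uniformly in $h$. The min-max values of an operator $A$ are denoted by $\lambda_n(A)$.

\begin{theorem}\label{thm.main}
Under Assumption \ref{hyp}, there are real functions $b_{j,k}\in C^\infty(\Gamma\times\R)$, $j,k\geq1$, with the following property. Let $\Lambda\in\R$, and let $J\geq1$ be such that $b_{J+1,0}\geq\Lambda+2$. For $j\leq J$, choose real symbols $\tilde b_j\in S(1)$ such that
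\[\tilde b_j\sim\sum_{k\geq0}\hbar^kb_{j,k}\ \text{ on }\{b_{j,0}<\Lambda+2\}\,,\qquad\tilde b_j\geq\Lambda+\tfrac12\ \text{ on }\{b_{j,0}\geq\Lambda+1\}\,,\]
and let $\BB=\bigoplus_{j\leq J}\Op(\tilde b_j)$. Then
\[\lambda_n(h)=\Theta_0h+h^{\frac43}\lambda_n(\BB)+\OO(h^\infty)\,,\]
uniformly for all $n$ such that $\lambda_n(h)\leq\Theta_0h+\Lambda h^{\frac43}$ or $\lambda_n(\BB)\leq\Lambda$.
\end{theorem}

Such $\tilde b_j$ are obtained by Borel summation and a cutoff. At the bottom of the spectrum, $\BB$ reduces to a Schr\"odinger operator, whatever the shape of $K$. Let
\[\mathfrak g=\frac{\alpha_0\nu_1''(\zeta_0)}{2E}\,,\qquad V_0=\Tm K\,,\]
and, with $\vartheta=8\zeta_0\Tm$,
\begin{equation}\label{eq.V1}
V_1=-\frac{u(0)^2}6(2\kappa_\perp+3\kappa_\parallel)+\frac{\mu'''(\xi_0)\,\kappa_\parallel}{360\,\alpha_0E}\Big(3\alpha_0(\vartheta-1)\sin^2\phi-(\vartheta+9)\cos^2\phi\Big)\,.
\end{equation}

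\begin{theorem}\label{thm.bottom}
Under Assumption \ref{hyp}, there are real smooth functions $V_2,V_3,V_4$ and real locally constant functions $c_0,c_1,c_2$ on $\Gamma$ with the following property. Set
\[U_h=h^{\frac43}\sum_{k=0}^4h^{\frac k6}V_k\,,\qquad\mathscr S_h=h^2D_s\,\mathfrak g\,D_s+U_h-\min_\Gamma U_h\,,\]
where $\mathscr S_h$ acts on $\mathcal H(\Psi_h)$ and $\Psi_h=\Phi_h+c_0h^{-\frac13}+c_1h^{-\frac16}+c_2$. Then, for each $n\geq1$,
\[\lambda_n(h)=\Theta_0h+\min_\Gamma U_h+(1+o(1))\lambda_n(\mathscr S_h)+o(h^2)\,.\]
\end{theorem}

\begin{corollary}\label{cor}
Suppose that Assumption \ref{hyp} holds. Fix $n\geq1$, and let $d_0$ be the minimum of $V_1$ on $\{K=K_{\min}\}$.
\begin{enumerate}[\rm(i)]
\item We always have $\lambda_n(h)-\lambda_1(h)=\OO(h^{\frac53})$ and
\[\lambda_n(h)=\Theta_0h+K_{\min}\Tm h^{\frac43}+d_0h^{\frac32}+o(h^{\frac32})\,.\]
\item If all the global minima of $K$ are non-degenerate, there is a complete expansion
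\[\lambda_n(h)\sim\Theta_0h+K_{\min}\Tm h^{\frac43}+d_0h^{\frac32}+h^{\frac53}\sum_{k\geq0}d_{n,k}h^{\frac k6}\,.\]
When the minimum is unique, $d_{n,0}=d_1+(n-\frac12)\varpi$ for some $d_1\in\R$.
\item Suppose that $K$ has a unique minimum $s_0$, where $K-K_{\min}$ vanishes exactly to order $2p\geq4$, and that $V_1'(s_0)\neq0$. Then, for some $c>0$ independent of $n$,
\[\lambda_{n+1}(h)-\lambda_n(h)=(c+o(1))\,h^{\frac53+\frac{p-1}{12p-6}}\,.\]
\item For each $\Lambda$, the number of eigenvalues not exceeding $\Theta_0h+\Lambda h^{\frac43}$ is
\[\frac{h^{-\frac13}}{2\pi}\sum_{j\geq1}\big|\{b_{j,0}\leq\Lambda\}\big|+o(h^{-\frac13})\,.\]
\end{enumerate}
\end{corollary}

The last statement needs no geometric hypothesis.

\begin{theorem}\label{thm.all}
Let $\Omega\subset\R^3$ be any smooth bounded domain.
\begin{enumerate}[\rm(i)]
\item For each $n\geq1$, we have $\lambda_n(h)=\Theta_0h+K_{\min}\Tm h^{\frac43}+\OO(h^{\frac32})$.
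\item Let $\A=\frac12(-x_2,x_1,0)$, and let $\mathsf E(B)=B^2\lambda_1(1/B)$ be the lowest Neumann eigenvalue of $(-i\nabla-B\A)^2$. Its one-sided derivatives satisfy
\[|\mathsf E'_\pm(B)-\Theta_0|\leq\tfrac12+\OO(B^{-\frac1{12}})\qquad\text{as }B\to+\infty\,.\]
In particular, $\mathsf E$ is strictly increasing for large $B$.
\end{enumerate}
\end{theorem}

\begin{remark}~
\begin{enumerate}[i)]
\item Corollary \ref{cor}(ii) contains Theorem \ref{thm.HR} and identifies its constant $d_0$. For a single non-degenerate well, the possibility of a full expansion is mentioned without proof in \cite{HR}. In two dimensions, such an expansion is due to Fournais and Helffer \cite{FH06}, and a reduction modulo $\OO(h^\infty)$ to Fahs, Le Treust, Raymond and V\~u Ng\d{o}c \cite{FLRV}.
\item For an ellipsoid with a vertical axis and a non-circular equator, $K$ has two non-degenerate minima. They produce the same series, so that $\lambda_{2k}(h)-\lambda_{2k-1}(h)=\OO(h^\infty)$. We do not determine the size of this splitting.
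\item If $\Omega$ is invariant under the rotations about a vertical axis and $\Gamma$ is connected, then $\mathfrak g$ and the $V_k$ are constant. Thus $\lambda_1(\mathscr S_h)=\mathfrak gh^2|\Gamma|^{-2}\mathrm{dist}(\Psi_h,2\pi\mathbb Z)^2$. This is the oscillation discovered for the ball in \cite{FP11}. For the ball, our coefficient $\mathfrak g$ differs from the one stated in the arXiv version of \cite{FP11} by the factor $\frac12\nu_1''(\zeta_0)$.
\item The remainder in Theorem \ref{thm.all}(i) is optimal. Indeed, among spheroids, $\kappa_\perp$ can vary while $\kappa_\parallel$ is fixed, so $d_0\neq0$ in general. Pan conjectured the corresponding two-term law for the third critical field without geometric hypotheses; see the discussion in \cite{FH09}. When Assumption \ref{hyp} fails, we do not go beyond this remainder.
\item The monotonicity in Theorem \ref{thm.all}(ii) is called strong diamagnetism. It was known in the plane \cite{FH07} and for the ball \cite{FP11}. It was also known under the hypotheses of \eqref{eq.HM}, provided that $K\not\equiv K_{\min}$ on each component of $\Gamma$ \cite{FH09}. The general case is posed as an open question in \cite[Section 1.2]{FP11}.
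\end{enumerate}
\end{remark}

\subsection{Organization and strategy}
The scales, and the successive appearance of the two model operators, come from \cite{HM04,HR}. The proof in \cite{HR} rests on several microlocalizations of the eigenfunctions and on two Grushin reductions in the spirit of \cite{M07}. We proceed differently, and we need to know the eigenfunctions at leading order only.

In Section \ref{sec.2}, which applies to any smooth domain, we show that a low-lying state is close to $u\otimes f$, where $f$ is a function on $\partial\Omega$ with a small magnetic gradient. We obtain $f$ by averaging along the horizontal sections of the boundary. In Section \ref{sec.3}, we solve an intertwining equation in formal series, as in space-adiabatic perturbation theory \cite{PST}. In Section \ref{sec.4}, we quantize the solution. The resulting operator $\WW$ turns eigenfunctions of $\BB$ into quasimodes of $\mathscr L_h$, and its adjoint does the converse, both with errors $\OO(h^\infty)$. Theorem \ref{thm.main} then reduces to a lower bound for $\WW^*$, which Section \ref{sec.2} provides.

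Section \ref{sec.5} analyses the one-dimensional operator. Section \ref{sec.6} proves Theorem \ref{thm.all}, using only Section \ref{sec.2} and Corollary \ref{cor}(i). The coefficient $V_1$ is computed in Appendix \ref{sec.app}.

We fix $\chi\in C_0^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-\frac12,\frac12]$. All estimates are for $h$ small enough, and the constants may depend on $\Lambda$.

\section{A first reduction to the boundary}\label{sec.2}

Assumption \ref{hyp} is not used in this section.

\subsection{The quadratic form in tubular coordinates}
Near the boundary, write $x=y-t\nn(y)$ with $y\in\partial\Omega$ and $0<t<t_0$. We identify vector fields and one-forms on $\partial\Omega$. The contraction of the magnetic two-form with $\partial_t$ is $V\mapsto\langle\mm,(1-tW)V\rangle$. After the change of gauge that removes the $\dd t$ component, the potential is therefore
\begin{equation}\label{eq.gauge}
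\A_0+t\mm-\tfrac12t^2W\mm\,,
\end{equation}
where $\A_0$ is the pull-back of $\A$ to $\partial\Omega$. The pull-back of the two-form to a level set of $t$ is $n_3\det(1-tW)\dd S$. Comparing the terms of order $0$ and $1$ in $t$, we find that $\mathcal A=\A_0+\hbar^3\xi_0\mm$ satisfies
\begin{equation}\label{eq.dA}
\dd\mathcal A=n_3(1-\hbar^3\xi_0\operatorname{tr}W)\,\dd S\,.
\end{equation}
We introduce the magnetic gradient on the boundary
\[\PP=-i\hbar^3\nabla_{\partial\Omega}-\hbar^{-3}\mathcal A\,.\]
Set $t=\hbar^3\tau$. We regard functions on the collar as functions of $(y,\tau)$, after the change of gauge and a multiplication by $h^{1/4}$. The $L^2(\Omega)$ norm becomes that of the measure $\dd M=\det(1-\hbar^3\tau W)\dd S\dd\tau$. For $\psi$ supported in the collar, we have exactly
\begin{equation}\label{eq.form}
\begin{split}
h^{-1}\mathscr Q_h(\psi)&=\int\big(|\partial_\tau\psi|^2+|(1-\hbar^3\tau W)^{-1}Z\psi|^2\big)\dd M\,,\\
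Z&=\PP+(\xi_0-\tau)\mm+\tfrac12\hbar^3\tau^2W\mm\,.
\end{split}
\end{equation}
The norm of $L^2(\partial\Omega\times\R_+,\dd S\dd\tau)$ is denoted by $\|\cdot\|_0$.

\subsection{Rough localization}
We extend $n_3$ to a smooth function on $\overline\Omega$, independent of $t$ in the collar. The following facts hold in every smooth domain; see \cite[Chapter 9]{FH10}, or \cite[Section 2]{HR}.
\begin{enumerate}[---]
\item For $\psi\in H_0^1(\Omega)$, we have $\mathscr Q_h(\psi)\geq h\|\psi\|^2$.
\item For $\psi\in H^1(\Omega)$ supported in the collar, $\mathscr Q_h(\psi)\geq\int(h\mathfrak s(\arcsin n_3)-Ch^{\frac54})|\psi|^2\dd x$. Here the half-space energy $\mathfrak s$ satisfies $\mathfrak s(\theta)\geq\Theta_0+c|\theta|$ with $c>0$.
\item Eigenfunctions with eigenvalue at most $\Theta_0h+o(h)$ satisfy $\|e^{ct/h^{1/2}}\psi\|\leq C\|\psi\|$, where $t=\mathrm{dist}(x,\partial\Omega)$ and $c>0$.
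\end{enumerate}

\begin{lemma}\label{lem.agmon}
There are $c,C>0$ such that every normalized eigenfunction with eigenvalue $\lambda\leq\Theta_0h+\Lambda h^{\frac43}$ satisfies
\[\int_\Omega e^{c(t/h^{1/2}+|n_3|/h^{1/4})}\big(|\psi|^2+h^{-1}|(-ih\nabla-\A)\psi|^2\big)\dd x\leq C\,.\]
\end{lemma}
\begin{proof}
The first two facts and a fixed partition of unity give $\mathscr L_h\geq\Theta_0h+ch|n_3|-Ch^{\frac54}$. We insert this in Agmon's identity
\[\mathscr Q_h(e^\varphi\psi)=\lambda\|e^\varphi\psi\|^2+h^2\|e^\varphi\psi\nabla\varphi\|^2\,,\]
with $\varphi=|n_3|/h^{1/4}$. We get $\int(c\varphi-C)e^{2\varphi}|\psi|^2\leq0$, hence $\|e^\varphi\psi\|\leq C$. The identity then bounds the weighted magnetic gradient. It does so for the weight $ct/h^{1/2}$ as well. The Cauchy--Schwarz inequality combines the two weights.
\end{proof}

Let $\Pi_\Lambda$ be the spectral projection of $\mathscr L_h$ on $(-\infty,\Theta_0h+\Lambda h^{\frac43}]$. Since $\mathscr Q_h(\psi)\geq\frac{h^2}2\|\nabla\psi\|^2-C\|\psi\|^2$, Weyl's law for the Neumann Laplacian gives
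\begin{equation}\label{eq.rank}
\operatorname{rank}\Pi_\Lambda=\OO(h^{-3})\,.
\end{equation}

\subsection{Factorization of the low-lying states}
The tangent fields $\mm$ and $\ee=\ee_3-n_3\nn$ are orthogonal, and both have length $(1-n_3^2)^{1/2}$. Set
\[X=\mm\cdot\PP\,,\qquad Y=\ee\cdot\PP\,.\]
The field $\mm=\nn\times\nabla_{\partial\Omega}x_3$ is divergence free. Hence $X$ is essentially self-adjoint on $C^\infty(\partial\Omega)$. Up to a phase, $e^{i\theta X}$ is the composition with the flow of $\mm$ at time $\hbar^3\theta$. We also have
\begin{equation}\label{eq.XY}
[X,Y]=i\,\dd\mathcal A(\mm,\ee)-i\hbar^3[\mm,\ee]\cdot\PP\,.
\end{equation}
Consider the model form
\[\mathfrak q(\psi)=\|\partial_\tau\psi\|_0^2+\|(X+\xi_0-\tau)\psi\|_0^2+\|Y\psi\|_0^2\,.\]
In \eqref{eq.form}, we have $|Z\psi|^2\geq|\mm\cdot Z\psi|^2+|\ee\cdot Z\psi|^2$. The triangle inequality thus gives, for $\psi$ supported in the collar,
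\begin{equation}\label{eq.qupper}
\mathfrak q(\psi)^{\frac12}\leq\Big(h^{-1}\!\int_\Omega(1+Ct)|(-ih\nabla-\A)\psi|^2\dd x\Big)^{\frac12}+C\big\|\big(\hbar^3\tau^2+(1+\tau)n_3^2\big)\psi\big\|_0\,.
\end{equation}

Let $\Pi_u^\perp$ be the orthogonal projection on $u^\perp$ in $L^2(\R_+)$. For some $c>0$ and all $x\in\R$,
\[\mathfrak h_{\xi_0+x}-\Theta_0\geq c\big(\min(1,x^2)+\Pi_u^\perp\big)\,.\]
Indeed, $\mu(\xi_0+x)-\Theta_0\geq c\min(1,x^2)$, which suffices for $x$ away from $0$. For small $x$, the second eigenvalue stays away from $\Theta_0$, and the ground state differs from $u$ by $\OO(x)$. As $X$ commutes with $\tau$ and $\partial_\tau$, the spectral theorem for $X$ yields
\begin{equation}\label{eq.qlower}
\mathfrak q(\psi)\geq\Theta_0\|\psi\|_0^2+c\|\min(1,|X|)\psi\|_0^2+c\|\Pi_u^\perp\psi\|_0^2+\|Y\psi\|_0^2\,.
\end{equation}

\begin{lemma}\label{lem.lower}
We have $\lambda_1(h)\geq\Theta_0h-Ch^{\frac32}$.
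\end{lemma}
\begin{proof}
We may assume that $\lambda_1(h)\leq\Theta_0h$. Apply \eqref{eq.qupper} and \eqref{eq.qlower} to $\chi(t/t_0)\psi$, where $\psi$ is a normalized ground state. By Lemma \ref{lem.agmon}, all the error terms are $\OO(h^{\frac12})$. Thus $\Theta_0^{1/2}\leq(\lambda_1(h)/h+Ch^{\frac12})^{1/2}+Ch^{\frac12}$.
\end{proof}

\begin{proposition}\label{prop.fact}
Let $\psi\in\operatorname{ran}\Pi_\Lambda$ be normalized, and set $\psi_1=\chi(t/h^{\frac5{12}})\chi(n_3/h^{\frac5{24}})\psi$. Then $\|\psi-\psi_1\|_{H^1(\Omega)}=\OO(h^\infty)$ and $\mathfrak q(\psi_1)\leq C$. Moreover, there is $f\in C^\infty(\partial\Omega)$, supported in $\{|n_3|\leq\hbar\}$, such that
\[\|\psi_1-u\otimes f\|_0\leq C\hbar\,,\qquad\|\PP f\|\leq C\hbar\,.\]
These estimates are uniform with respect to $\psi$.
\end{proposition}
\begin{proof}
The first claim follows from Lemma \ref{lem.agmon} and \eqref{eq.rank}. On the support of $\psi_1$, we have $\tau\leq\hbar^{-1/2}$ and $n_3^2\leq\hbar^{5/2}$. Hence $\|\psi_1\|_0=1+\OO(\hbar^2)$, and \eqref{eq.qupper} gives $\mathfrak q(\psi_1)\leq\Theta_0+C\hbar^2$.

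Let $g=\int\psi_1u\,\dd\tau\in C^\infty(\partial\Omega)$. By \eqref{eq.qlower},
\[\|\psi_1-u\otimes g\|_0+\|\min(1,|X|)g\|+\|Yg\|\leq C\hbar\,.\]
Also, $\|Xg\|\leq\mathfrak q(\psi_1)^{1/2}+\|(\xi_0-\tau)u\|\,\|\psi_1\|_0\leq C$. Define
\[g_\theta=e^{i\theta X}g\,,\qquad f=\int_0^1g_\theta\,\dd\theta\,.\]
We have $Xf=-i(e^{iX}-1)g$, and $|e^{i\theta x}-1|\leq2\min(1,|x|)$ for $0\leq\theta\leq1$. Therefore $\|f-g\|+\|Xf\|\leq C\hbar$.

The $g_\theta$ are supported in $\{|n_3|\leq\hbar\}$, where $(\mm,\ee)$ is a frame. By \eqref{eq.dA} and \eqref{eq.XY},
\[\Big\|\frac{\dd}{\dd\theta}\big(e^{-i\theta X}Yg_\theta\big)\Big\|=\|[X,Y]g_\theta\|\leq C\hbar+C\hbar^3\big(\|Xg\|+\|Yg_\theta\|\big)\,.\]
Gr\"onwall's lemma gives $\|Yg_\theta\|\leq C\hbar$. Hence $\|Yf\|\leq C\hbar$, and the bound on $\PP f$ follows.
\end{proof}

\section{A formal reduction near $\Gamma$}\label{sec.3}

Assumption \ref{hyp} is in force in Sections \ref{sec.3}--\ref{sec.5}. The constructions are carried out on each component $\Gamma'$ of $\Gamma$.

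\subsection{Geodesic coordinates and rescaling}
In the coordinates $(r,s)$, the metric of $\partial\Omega$ is $\dd r^2+\ell(r,s)^2\dd s^2$, with $\ell(0,s)=1$. Set $r=\hbar^2\rho$ and
\[F_\hbar(\rho,s)=\hbar^{-4}\int_0^{\hbar^2\rho}n_3(1-\hbar^3\xi_0\operatorname{tr}W)\,\ell\,\dd r=\beta(s)\frac{\rho^2}2+\OO\big(\hbar^2\langle\rho\rangle^3\big)\,.\]
Let $s$ run over $\R$. By \eqref{eq.dA}, we have $\mathcal A=\hbar^4F_\hbar\,\dd s+\dd G$, where $G$ increases by $\oint_{\Gamma'}\mathcal A=h\Phi_h$ over a period. We multiply functions by $\hbar e^{-iG/h}$. They then satisfy the Floquet condition of $\mathcal H(\Phi_h)$, and $\dd M$ is replaced by
\[\mathcal J\,\dd\rho\,\dd s\,\dd\tau\,,\qquad\mathcal J=\ell\det(1-\hbar^3\tau W)\,.\]
In the orthonormal frame $(\partial_r,\ell^{-1}\partial_s)$,
\begin{equation}\label{eq.P}
\PP=\hbar\big(D_\rho\,,\ \ell^{-1}(\eps D_s-F_\hbar)\big)\,.
\end{equation}

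By \eqref{eq.form}, $h^{-1}\mathscr L_h$ becomes a differential operator $\mathscr N$ with the boundary condition $\partial_\tau\psi|_{\tau=0}=0$. It is a polynomial of degree two in $(D_\tau,D_\rho,\eps D_s)$. Its coefficients are finite sums of polynomials in $(\hbar,\rho,\tau)$ multiplied by smooth functions of $(\hbar^2\rho,s,\hbar^3\tau)$, periodic in $s$.

Taylor's formula turns the Weyl symbol of $\mathscr N$ with respect to $s$ into a formal series $\fn=\sum_{k\geq0}\hbar^k\fn_k(s,\sigma)$. Each $\fn_k$ is a differential operator in $(\rho,\tau)$ with polynomial coefficients. Let
\[p=\sigma-\beta\frac{\rho^2}2\,,\qquad\fX=-\sin\phi\,D_\rho+\cos\phi\,p\,.\]
The symbol of $X$ is $\hbar\fX+\hbar^3\fX'+\dots$, where $\fX'$ does not act on $\tau$, and $|\mm|^2=1+\OO(\hbar^4\rho^2)$. We then read from \eqref{eq.form} that
\begin{equation}\label{eq.nk}
\begin{gathered}
\fn_0=\mathfrak h_{\xi_0}\,,\qquad\fn_1=2(\xi_0-\tau)\fX\,,\qquad\fn_2=D_\rho^2+p^2\,,\\
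\fn_3=2(\xi_0-\tau)\fX'+(\kappa_\perp+\kappa_\parallel)\partial_\tau+\kappa_\perp\big(2\tau(\xi_0-\tau)^2+\tau^2(\xi_0-\tau)\big)\,.
\end{gathered}
\end{equation}

\subsection{The Montgomery bands}
Let $\mathcal S$ be the Schwartz space on $\R_\rho\times[0,\infty)_\tau$, and let $\mathcal S_{\rm N}$ be the subspace defined by the Neumann condition. The reduced resolvent $R=(\mathfrak h_{\xi_0}-\Theta_0)^{-1}\Pi_u^\perp$ maps $\mathcal S$ continuously into $\mathcal S_{\rm N}$. Write $\mathsf y=2(\xi_0-\tau)$, so that $\mathfrak h_{\xi_0+x}=\mathfrak h_{\xi_0}+x\mathsf y+x^2$. Since $\mathsf yu\perp u$, perturbation theory gives
\begin{equation}\label{eq.pert}
\alpha_0=1-\langle\mathsf yR\mathsf yu,u\rangle\,,\qquad\tfrac16\mu'''(\xi_0)=\langle\mathsf yR\mathsf yR\mathsf yu,u\rangle\,.
\end{equation}
We multiply formal series with the Moyal product
\[a\#a'=\sum_{k\geq0}\frac1{k!}\Big(\frac{\hbar^2}{2i}\Big)^k(\partial_\sigma\partial_{s'}-\partial_s\partial_{\sigma'})^k\,a(s,\sigma)a'(s',\sigma')\Big|_{(s',\sigma')=(s,\sigma)}\,.\]
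For $v\in C^\infty(\Gamma\times\R;\mathcal S(\R_\rho))$, set
\[Tv=\big(1-\hbar R\fn_1+\hbar^2(R\fn_1)^2\big)(uv)\,.\]
As $\fn_0$ does not depend on $(s,\sigma)$, the Moyal corrections in $\fn\#Tv$ start at order $\hbar^3$. Using \eqref{eq.pert}, we get
\begin{equation}\label{eq.T}
(\fn-\Theta_0)\#Tv=\hbar^2u\,\mathfrak Mv+\OO(\hbar^3)\,,\qquad\mathfrak M=D_\rho^2+p^2+(\alpha_0-1)\fX^2\,.
\end{equation}

As in \cite{HR}, we complete the square. With $\gamma=(1-\alpha_0)\sin\phi\cos\phi/E$,
\[\mathfrak M=E(D_\rho+\gamma p)^2+\frac{\alpha_0}Ep^2\,,\qquad\fX=-\sin\phi\,(D_\rho+\gamma p)+\frac{\cos\phi}Ep\,.\]
Conjugate by $e^{i\gamma(\sigma\rho-\beta\rho^3/6)}$ and set $\rho=(E/K)^{1/2}x$. With $q=\sigma/\omega-x^2/2$, the two operators become
\begin{equation}\label{eq.Mont}
\mathfrak M\simeq K(D_x^2+q^2)\,,\qquad\fX\simeq\Big(\frac K{\alpha_0E}\Big)^{\frac12}\big(-\alpha_0^{\frac12}\sin\phi\,D_x+\cos\phi\,q\big)\,.
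\end{equation}
The eigenvalues of $\mathfrak M(s,\sigma)$ are therefore the $b_{j,0}(s,\sigma)$ of \eqref{eq.bj0}, and they are simple. The real normalized eigenfunctions of the Montgomery operator, chosen smooth in $\xi\in\R$, provide an orthonormal eigenbasis $v_j\in C^\infty(\Gamma\times\R;\mathcal S(\R))$ of $\mathfrak M$.

\subsection{The intertwining equation}

\begin{proposition}\label{prop.formal}
For each $j\geq1$, there are formal series $w_j=uv_j+\OO(\hbar)$, with coefficients in $C^\infty(\Gamma\times\R;\mathcal S_{\rm N})$, and $b_j=\sum_{k\geq0}\hbar^kb_{j,k}$, with real smooth coefficients, such that
\begin{equation}\label{eq.inter}
\fn\#w_j=w_j\#(\Theta_0+\hbar^2b_j)\,.
\end{equation}
\end{proposition}
\begin{proof}
Suppose that, for some $k\geq1$, we have found $w=uv_j+\OO(\hbar)$ and $b=b_{j,0}+\OO(\hbar)$ such that
\begin{equation}\label{eq.induction}
\fn\#w-w\#(\Theta_0+\hbar^2b)=\hbar^{k+2}F+\OO(\hbar^{k+3})\,,\qquad F\in C^\infty(\Gamma\times\R;\mathcal S)\,.
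\end{equation}
For $k=1$, we take $w=Tv_j$ and $b=b_{j,0}$, by \eqref{eq.T}. Replace $w$ by $w+\hbar^kTv-\hbar^{k+2}RF$ and $b$ by $b+\hbar^kc$. By \eqref{eq.T}, the coefficient of $\hbar^{k+2}$ becomes
\[u\big(F_0+(\mathfrak M-b_{j,0})v-cv_j\big)\,,\qquad F_0=\int Fu\,\dd\tau\,.\]
It vanishes if $c=\langle F_0,v_j\rangle$ and if $v\perp v_j$ solves $(\mathfrak M-b_{j,0})v=cv_j-F_0$. By \eqref{eq.Mont}, this $v$ belongs to $C^\infty(\Gamma\times\R;\mathcal S(\R))$. The induction gives a solution $(w,b)$ of \eqref{eq.inter}.

It remains to make $b$ real. The scalar series $N=\int\overline w\#\mathcal J\#w\,\dd\rho\dd\tau=1+\OO(\hbar)$ is real. So are its Moyal powers $N^{\pm1/2}$, defined by the binomial series. The pair
\[w_j=w\#N^{-1/2}\,,\qquad b_j=N^{1/2}\#b\#N^{-1/2}=b+\OO(\hbar^3)\]
still solves \eqref{eq.inter}, and $\int\overline{w_j}\#\mathcal J\#w_j\,\dd\rho\dd\tau=1$. Consequently,
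\[\Theta_0+\hbar^2b_j=\int\overline{w_j}\#(\mathcal J\#\fn)\#w_j\,\dd\rho\dd\tau\,.\]
Now $\mathcal J\mathscr N$ is the sum of $D_\tau\mathcal JD_\tau$ and of an operator in $(\rho,s)$ that is formally self-adjoint for $\dd\rho\,\dd s$. The coefficients of $\mathcal J\#\fn$ are thus symmetric on $\mathcal S_{\rm N}$, and the last integral is real.
\end{proof}

\begin{remark}
The recursion involves only the local geometry and no arbitrary choice. Hence the $b_j$ are invariant under every rotation about a vertical axis that preserves $\Omega$.
\end{remark}

\section{Intertwining operators and spectral consequences}\label{sec.4}

We use the standard semiclassical calculus \cite[Chapters 7--9]{DS}, also for symbols with values in a Hilbert space. For symbols periodic in $s$, it holds on $\mathcal H(\Phi)$ uniformly in $\Phi$. Set
\[\MM=h^{-\frac43}(\mathscr L_h-\Theta_0h)\,.\]

\subsection{Quantization of the formal solution}
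Let $a=\sum\hbar^ka_k$ be a scalar formal series whose coefficients are supported in a fixed compact set. Choose a Borel sum of $w_j\#a$ in $C_0^\infty(\Gamma\times\R;\mathcal S_{\rm N})$, and define
\[\WW_j(a)=\chi(r/t_0)\chi(t/t_0)\,\Op(w_j\#a):\mathcal H(\Phi_h)\to L^2(\Omega)\,.\]
Here we undo the changes of variables and of gauge, and $t_0$ is small enough. The range of $\WW_j(a)$ lies in the domain of $\mathscr L_h$.

By the Calder\'on--Vaillancourt theorem, $\Op(w_j\#a)$ remains uniformly bounded when it is multiplied on the left by any monomial in $\rho,\tau,D_\rho,D_\tau,\eps D_s$. So the cutoffs only produce errors $\OO(\hbar^\infty)$, and a Taylor remainder of order $N$ in the coefficients of $\mathscr N$ produces an error $\OO(\hbar^N)$. From \eqref{eq.inter} and the composition theorem, we obtain, in operator norm,
\begin{equation}\label{eq.W}
\MM\WW_j(a)=\WW_j(b_j\#a)+\OO(\hbar^\infty)\,,\qquad\WW_j(a)\Op(c)=\WW_j(a\#c)+\OO(\hbar^\infty)\,.
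\end{equation}
The second formula holds for every $c\in S(1)$ that has an expansion in $\hbar$ near the support of $a$. For the same reasons, in scalar products we may replace $\WW_j(a)$ by $u\otimes\Op(a_0v_j)$ and $\mathcal J$ by $1$, with an error $\OO(\hbar)$.

\begin{lemma}\label{lem.ell}
If $a$ is supported in $\{b_{j,0}\geq\Lambda+1\}$, then $\Pi_\Lambda\WW_j(a)=\OO(\hbar^\infty)$.
\end{lemma}
\begin{proof}
Let $\MM\psi=z\psi$ with $\|\psi\|=1$ and $z\leq\Lambda$. By Lemma \ref{lem.lower}, $z\geq-1$. We solve $(b_j-z)\#a_z=a$ recursively. The coefficients of $a_z$ are supported in the support of $a$, and their derivatives are bounded uniformly in $z$. By \eqref{eq.W},
\[\WW_j(a)=(\MM-z)\WW_j(a_z)+\OO(\hbar^\infty)\,.\]
Hence $\WW_j(a)^*\psi=\OO(\hbar^\infty)$, uniformly. We conclude with \eqref{eq.rank}.
\end{proof}

For $j\leq J$, choose a real $\chi_j\in C_0^\infty(\{b_{j,0}<\Lambda+2\})$ equal to $1$ near $\{b_{j,0}\leq\Lambda+1\}$. For $j>J$, let $\chi_j=0$. Define
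\[\WW:\mathcal H(\Phi_h)^J\to L^2(\Omega)\,,\qquad\WW(f_1,\dots,f_J)=\sum_{j\leq J}\WW_j(\chi_j)f_j\,.\]

\subsection{Completeness}

\begin{proposition}\label{prop.complete}
For all $\psi\in\operatorname{ran}\Pi_\Lambda$, we have $\|\WW^*\psi\|\geq\frac12\|\psi\|$.
\end{proposition}
\begin{proof}
Let $\|\psi\|=1$, and let $f$ be given by Proposition \ref{prop.fact}. We express $f$ in the variables $(\rho,s)$ and use the norm of $L^2(\dd\rho\,\dd s)$. With $p_\hbar=\eps D_s-F_\hbar$, formula \eqref{eq.P} gives
\[\|f\|=1+\OO(\hbar)\,,\qquad\|D_\rho f\|+\|p_\hbar f\|\leq C\,.\]
We have $[D_\rho,p_\hbar]=i\partial_\rho F_\hbar$. By Assumption \ref{hyp}, $\rho\,\partial_\rho F_\hbar\geq c\rho^2$ on the support of $f$. An integration by parts gives
\[c\int\frac{\rho^2}{\langle\rho\rangle}|f|^2\leq\Big|\Big\langle[D_\rho,p_\hbar]f,\frac\rho{\langle\rho\rangle}f\Big\rangle\Big|\leq\|p_\hbar f\|\big(2\|D_\rho f\|+\|f\|\big)\leq C\,.\]

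Fix a small $\delta>0$. The numbers $L,L',N,J'$ below depend on $\delta$, but not on $h$ or $\psi$. For $L$ large, $f_1=\chi(\rho/L)f$ satisfies $\|f-f_1\|\leq\delta$. The functions $\rho f_1$, $D_\rho f_1$ and $\eps D_sf_1$ are uniformly bounded in $L^2$. Let $\pi_N$ be the projection on the first $N$ Hermite functions of $\rho$. For $N$ and $L'$ large,
\[f_2=\mathbf 1_{[-L',L']}(\eps D_s)\,\pi_Nf_1\qquad\text{satisfies}\qquad\|f-f_2\|\leq2\delta\,.\]

Choose $\theta\in C_0^\infty(\R_\sigma;[0,1])$ equal to $1$ on $[-L',L']$ and on $\{b_{1,0}\leq\Lambda+2\}$. The projections $Q_{J'}(s,\sigma)$ on the span of $v_1,\dots,v_{J'}$ increase to the identity. By Dini's theorem, there is $J'\geq J$ such that $\|\pi_N(1-Q_{J'})\pi_N\|\leq\delta$ on $\Gamma\times\operatorname{supp}\theta$. Let
\[\mathcal V(g_1,\dots,g_{J'})=\sum_{j\leq J'}\Op(\theta v_j)g_j\,.\]
Then $\mathcal V^*\mathcal V=\theta(\eps D_s)^2+\OO(\eps)$, so $\|\mathcal V\|\leq1+o(1)$. Up to $\OO(\eps)$, the operator $\pi_N\mathcal V\mathcal V^*\pi_N$ has the $N\times N$ matrix symbol $\theta^2\pi_NQ_{J'}\pi_N\geq(1-\delta)\theta^2\pi_N$. G\aa rding's inequality gives
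\[\|\mathcal V^*f_2\|^2\geq(1-\delta-o(1))\|f_2\|^2\,.\]
Thus $\|\mathcal V^*f\|\geq\frac34$ if $\delta$ and then $h$ are small enough.

By Proposition \ref{prop.fact}, $\WW_j(\theta)^*\psi=\Op(\theta v_j)^*f+\OO(\hbar)$. Moreover, $\theta-\chi_j$ is supported in $\{b_{j,0}\geq\Lambda+1\}$. So Lemma \ref{lem.ell} gives $\WW_j(\theta)^*\psi=\WW_j(\chi_j)^*\psi+\OO(\hbar^\infty)$ for all $j\leq J'$. Therefore $\|\WW^*\psi\|=\|\mathcal V^*f\|+\OO(\hbar)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}
We compare eigenvalues by means of the classical estimate for the Sylvester equation, which goes back at least to \cite{DK}.

\begin{lemma}\label{lem.compare}
Let $A$ and $A'$ be self-adjoint and bounded below, and suppose that $\mathbf 1_{(-\infty,\Lambda]}(A)$ has a finite-dimensional range $\mathcal F$. Let $\delta>0$, and let $S:\mathcal F\to\mathrm{Dom}(A')$ be linear, with
\[\|Sf\|\geq\tfrac12\|f\|\,,\qquad\|(A'S-SA)f\|\leq\delta\|f\|\qquad(f\in\mathcal F)\,.\]
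Then $\lambda_n(A')\leq\lambda_n(A)+3\delta$ whenever $\lambda_n(A)\leq\Lambda$.
\end{lemma}
\begin{proof}
Let $\lambda=\lambda_n(A)$, $Q=\mathbf 1_{(-\infty,\lambda]}(A)$, $Q'=\mathbf 1_{[\lambda+3\delta,\infty)}(A')$ and $\Sigma=Q'SQ$. Then
\[\Sigma=\int_0^\infty e^{-xA'}Q'(A'S-SA)Qe^{xA}\,\dd x\,,\]
so that $\|\Sigma\|\leq\int_0^\infty\delta e^{-3\delta x}\dd x=\frac13$. Hence $(1-Q')S$ is injective on $\operatorname{ran}Q$, and $1-Q'$ has rank at least $n$.
\end{proof}

Adding a compactly supported symbol to $\tilde b_j$ makes it at least $\Lambda+\frac12$ everywhere, and this changes $\Op(\tilde b_j)$ by a compact operator. So $\Pi'=\mathbf 1_{(-\infty,\Lambda]}(\BB)$ has finite rank. By the functional calculus,
\begin{equation}\label{eq.micro}
\Op(a)\,\mathbf 1_{(-\infty,\Lambda]}\big(\Op(\tilde b_j)\big)=\OO(\hbar^\infty)\quad\text{if }a\in S(1)\,,\ \operatorname{supp}a\subset\{b_{j,0}\geq\Lambda+1\}\,.
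\end{equation}
By \eqref{eq.W}, the $j$-th component of $\MM\WW-\WW\BB$ is $\WW_j(b_j\#\chi_j-\chi_j\#b_j)+\OO(\hbar^\infty)$. This commutator is supported in $\operatorname{supp}\dd\chi_j$, a compact subset of $\{b_{j,0}>\Lambda+1\}$. Hence \eqref{eq.micro} and Lemma \ref{lem.ell} give, respectively,
\[(\MM\WW-\WW\BB)\Pi'=\OO(\hbar^\infty)\,,\qquad(\BB\WW^*-\WW^*\MM)\Pi_\Lambda=\OO(\hbar^\infty)\,.\]
As the $v_j$ are orthonormal, $\WW^*\WW=\bigoplus_j\Op(\chi_j^2)+\OO(\hbar)$. With \eqref{eq.micro}, this gives $\|\WW f\|\geq\frac12\|f\|$ on $\operatorname{ran}\Pi'$. Proposition \ref{prop.complete} is the corresponding bound for $\WW^*$.

Let $n$ be such that the smaller of $\lambda_n(\BB)$ and $\lambda_n(\MM)$ is at most $\Lambda$. Lemma \ref{lem.compare}, applied with $S=\WW$ or $S=\WW^*$, shows that the larger one exceeds it by $\OO(\hbar^\infty)$ at most, uniformly in $n$. This proves Theorem \ref{thm.main}.\qed

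\section{Analysis of the effective operator}\label{sec.5}

Take $\Lambda=\max V_0+1$, and choose $b=\tilde b_1$ smooth in $\hbar$ up to $\hbar=0$. Let
\[e_0=K_{\min}\Tm\,,\qquad\mathcal C=\{(s,\sigma):\sigma=\zeta_0\omega(s)\}\,.\]
Outside any fixed neighborhood of $\mathcal C$, we have $b\geq e_0+c$ for some $c>0$. For $j\geq2$, we have $\tilde b_j\geq e_0+c$ everywhere.

\subsection{Proof of Theorem \ref{thm.bottom}}
By the implicit function theorem, $\sigma\mapsto b(s,\sigma)$ has a non-degenerate minimum $\mathsf V_\hbar(s)$ at a point $\sigma_\hbar(s)=\zeta_0\omega(s)+\OO(\hbar)$. Both are smooth in $(s,\hbar)$. Near $\mathcal C$, we write
\[b=\mathsf V_\hbar+\eta^2g\,,\qquad\eta=\sigma-\sigma_\hbar(s)\,,\qquad\eta\#g\#\eta\sim\eta^2g+\eps^2\mathfrak r\,,\]
where $g$ and $\mathfrak r$ are real and smooth in $(s,\sigma,\hbar)$. On $\mathcal C$ and at $\hbar=0$, we have $g=\frac12K\omega^{-2}\nu_1''(\zeta_0)=\mathfrak g$. Let $\mathfrak r_0(s)$ be the value of $\mathfrak r$ there.

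We define $\sum_{k\leq4}\hbar^kV_k$ as the Taylor polynomial of $\mathsf V_\hbar-\hbar^4\mathfrak r_0$. Its first coefficients are $b_{1,0}|_{\mathcal C}=\Tm K$ and $b_{1,1}|_{\mathcal C}$. The latter equals \eqref{eq.V1} by Appendix \ref{sec.app}. We define $c_0+c_1\hbar+c_2\hbar^2$ as the Taylor polynomial of $\int_{\Gamma'}\sigma_\hbar\,\dd s$. This determines $\mathscr S_h$.

At a minimum point $s_h$ of $U_h$, we have $U_h(s)-\min U_h\leq Ch^{\frac43}(s-s_h)^2$. Test functions of width $h^{\frac16}$ then give
\begin{equation}\label{eq.Sh}
0\leq\lambda_n(\mathscr S_h)\leq C_nh^{\frac53}\,.
\end{equation}

For a small $\delta>0$, let $\chi^\delta=\chi((\sigma-\zeta_0\omega)/\delta)$ and $\hat\eta=\eps D_s-\sigma_\hbar$, and set
\[\BB^\delta=\hat\eta\,\Op\big(\mathfrak g+\chi^\delta(g-\mathfrak g)\big)\,\hat\eta+\mathsf V_\hbar-\eps^2\Op\big(\mathfrak r_0+\chi^\delta(\mathfrak r-\mathfrak r_0)\big)\,.\]
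For $h<h(\delta)$, the operators $\Op(\chi^\delta(g-\mathfrak g))$ and $\Op(\chi^\delta(\mathfrak r-\mathfrak r_0))$ have norm at most $C\delta$, with $C$ independent of $\delta$. Truncating $\sigma_\hbar$ at order $\hbar^2$ changes $\hat\eta$ by $\OO(\hbar^3)=o(\eps)$. Truncating the potential changes it by $\OO(\hbar^5)=o(\eps^2)$. Finally, a change of gauge removes the truncated $\sigma_\hbar$ and turns $\Phi_h$ into $\Psi_h$. Up to this unitary map, we get
\begin{equation}\label{eq.sandwich}
(1-C\delta)\mathscr S_h-C\delta h^2\leq h^{\frac43}\BB^\delta-\min U_h\leq(1+C\delta)\mathscr S_h+C\delta h^2\,.
\end{equation}
In particular, $\lambda_n(\BB^\delta)\to e_0$.

The symbol of $\BB^\delta$ is elliptic of order two at infinity. It is at least $e_0+c$ outside any fixed neighborhood of $\mathcal C$, and it equals $b+\OO(\hbar^\infty)$ near the support of $\chi^{\delta/4}$. By the functional calculus, there is $c_\delta>0$ such that the spectral subspaces of $\BB^\delta$ and $\Op(b)$ below $e_0+c_\delta$ are microlocalized in the interior of $\{\chi^{\delta/4}=1\}$. Lemma \ref{lem.compare}, applied in both directions with $S=\Op(\chi^{\delta/4})$, gives $\lambda_n(\Op(b))=\lambda_n(\BB^\delta)+\OO(\hbar^\infty)$.

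The other bands stay above $e_0+c$. So Theorem \ref{thm.main} yields
\begin{equation}\label{eq.firstband}
\lambda_n(h)=\Theta_0h+h^{\frac43}\lambda_n(\Op(b))+\OO(h^\infty)\,.
\end{equation}
We conclude with \eqref{eq.sandwich}, since $\delta$ is arbitrary.\qed

\subsection{Proof of Corollary \ref{cor}}
Item (i) follows from Theorem \ref{thm.bottom}, from \eqref{eq.Sh}, and from $\min(V_0+\hbar V_1)=e_0+\hbar d_0+o(\hbar)$. Item (iv) follows from Theorem \ref{thm.main} and Weyl's law for $\BB$. The level sets of $b_{j,0}$ are negligible, because $\nu_j$ is analytic and not constant.

\medskip
We turn to (ii). Let $s_i$ be the global minima of $K$ at which $V_1=d_0$. Near the point of $\mathcal C$ above $s_i$, the symbol $b$ has a non-degenerate local minimum at a point $z_i(\hbar)$, which is smooth in $\hbar$. Its value is
\[m_i(\hbar)=e_0+\hbar d_0+\hbar^2d^{(i)}+\OO(\hbar^3)\,.\]
The substitution $(s,\sigma)=z_i(\hbar)+\hbar(x,\xi)$ is implemented by a unitary map, since $\eps=\hbar^2$. It turns $\Op(b)$ into the formal series
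\[m_i(\hbar)+\hbar^2\sum_{k\geq0}\hbar^kP_{i,k}^{\rm W}(x,D_x)\,,\]
where the $P_{i,k}$ are real polynomials. The first one is half the Hessian of $b_{1,0}$. Its quantization has the simple eigenvalues $(l-\frac12)\varpi_i$, $l\geq1$, where $\varpi_i^2=2\mathfrak g(s_i)V_0''(s_i)$ is the Hessian determinant. The Rayleigh--Schr\"odinger recursion in $\mathcal S(\R)$, a Borel summation and a cutoff near $s_i$ give normalized quasimodes of $\Op(b)$ with errors $\OO(\hbar^\infty)$. Their energies have complete expansions
\[e_{i,l}\sim e_0+\hbar d_0+\hbar^2\gamma_{i,l}+\dots\,,\qquad\gamma_{i,l}=d^{(i)}+(l-\tfrac12)\varpi_i\,.\]

The potentials $h^{-4/3}U_h$ converge to $V_0$ in $C^\infty(\Gamma)$, and their local minima near $s_i$ are $m_i(\hbar)+\OO(\hbar^4)$. The other wells are higher by at least $c\hbar$. Apply the harmonic approximation \cite[Chapter 4]{DS} to $\mathscr S_h$. With Theorem \ref{thm.bottom} and \eqref{eq.firstband}, it shows that $\hbar^{-2}(\lambda_n(\Op(b))-e_0-\hbar d_0)$ tends to the $n$-th smallest of the $\gamma_{i,l}$, counted with multiplicity.

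Each value of the $\gamma_{i,l}$ thus corresponds to a cluster of eigenvalues, at distance at least $c\hbar^2$ from the rest of the spectrum. The cluster has as many elements as there are quasimodes with that value. These quasimodes come from distinct wells, so they are orthogonal. They therefore span the spectral subspace of the cluster modulo $\OO(\hbar^\infty)$, and the eigenvalues of the cluster are the corresponding $e_{i,l}+\OO(\hbar^\infty)$. Ordering the series lexicographically proves (ii).

\medskip
For (iii), set $s=s_0+\hbar^{\frac1{2p-1}}x$. The function $h^{-\frac43}\hbar^{-\frac{2p}{2p-1}}(U_h(s)-U_h(s_0))$ is at least $cx^{2p}-C|x|$. It converges in $C^\infty_{\rm loc}$ to
\[\frac{V_0^{(2p)}(s_0)}{(2p)!}x^{2p}+V_1'(s_0)x\,,\]
which has a unique minimum, and this minimum is non-degenerate. In these units, the semiclassical parameter of $\mathscr S_h$ is $\hbar^{\frac{3p-3}{2p-1}}$, which tends to $0$. The harmonic approximation gives
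\[\lambda_n(\mathscr S_h)=\big(c(n-\tfrac12)+o(1)\big)\,h^{\frac43}\hbar^{\frac{5p-3}{2p-1}}\]
for some $c>0$. This is much larger than $h^2$, and (iii) follows from Theorem \ref{thm.bottom}.\qed

\section{Arbitrary smooth domains}\label{sec.6}

\subsection{Proof of Theorem \ref{thm.all}(i)}
Under Assumption \ref{hyp}, this follows from Corollary \ref{cor}(i). Otherwise, $n_3$ and $\dd n_3$ vanish together at some $y_0\in\partial\Omega$. There $W\ee_3=0$, so that $K_{\min}=0$. The lower bound is then Lemma \ref{lem.lower}.

On the disc of radius $h^{\frac14}$ about $y_0$, we have $\dd\mathcal A=\OO(h^{\frac12})$ by \eqref{eq.dA}. In the radial gauge, $\mathcal A=\OO(h^{\frac34})$ on this disc. Dilating a fixed $n$-dimensional space of test functions, we get an $n$-dimensional space of functions $f$ with $\|\PP f\|^2\leq Ch^{\frac12}\|f\|^2$.

Insert $\psi=\chi(t/t_0)u(\tau)f(y)$ in \eqref{eq.form}. The terms containing $W$ are $\OO(h^{\frac12})\|f\|^2$. The cross term between $\PP$ and $(\xi_0-\tau)\mm$ is $\OO(h^\infty)\|f\|^2$ by \eqref{eq.moments}. Since $|\mm|\leq1$, we get $\mathscr Q_h(\psi)\leq(\Theta_0h+Ch^{\frac32})\|\psi\|^2$. The min-max principle gives the upper bound.\qed

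\subsection{Proof of Theorem \ref{thm.all}(ii)}
Let $h=1/B$. By analytic perturbation theory, the one-sided derivatives $\mathsf E'_\pm(B)$ exist. Each of them is equal to
\[-2\int_\Omega\A\cdot\mathbf j\,\dd x\,,\qquad\mathbf j=\Re\big(\overline\psi\,(-i\nabla-B\A)\psi\big)\,,\]
for some normalized ground state $\psi$. By part (i), the results of Section \ref{sec.2} apply to $\psi$.

Extend the boundary projection $x\mapsto y$ from the collar to a smooth map $(y_1,y_2,y_3)$ from $\overline\Omega$ to $\R^3$. The pull-back of $\A$ by this map is
\[\A^\partial=\tfrac12(y_1\nabla y_2-y_2\nabla y_1)\,.\]
In the collar, it is the form $\A_0$. By \eqref{eq.gauge}, we have $\A=\A^\partial+\A'+\nabla G$, where $G\in C^\infty(\overline\Omega)$ is real and $\A'=t\mm+\OO(t^2)$ near the boundary. Testing the eigenvalue equation against $G\psi$ and taking the imaginary part gives $\int\nabla G\cdot\mathbf j=0$. We now estimate the other two terms.

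\medskip
\emph{The term $\A^\partial$.} Let $g\in C^\infty(\overline\Omega;\mathbb C)$. Testing the equation against $|g|^2\psi$ gives
\[0\leq h^{-2}\big(\mathscr Q_h(g\psi)-\lambda_1(h)\|g\psi\|^2\big)=\int_\Omega|\nabla g|^2|\psi|^2\dd x+2\int_\Omega\Im(\overline g\nabla g)\cdot\mathbf j\,\dd x\,.\]
The choice $g=x_1\pm ix_2$ would only give $|\mathsf E'_\pm|\leq1$, a bound in the spirit of Lieb's paramagnetic inequality (see \cite{AHS}). We take $g=y_1\pm iy_2$ instead. Then $\Im(\overline g\nabla g)=\pm2\A^\partial$ and, in the collar,
\[|\nabla g|^2=(1-n_1^2)+(1-n_2^2)+\OO(t)=1+n_3^2+\OO(t)\,.\]
With Lemma \ref{lem.agmon}, we obtain
\begin{equation}\label{eq.half}
\Big|2\int_\Omega\A^\partial\cdot\mathbf j\,\dd x\Big|\leq\frac12+Ch^{\frac12}\,.
\end{equation}

\emph{The term $\A'$.} Let $\psi_1$ and $f$ be given by Proposition \ref{prop.fact}. On the support of $\psi_1$, we have $\tau\leq\hbar^{-1/2}$ and $n_3^2\leq\hbar^{5/2}$. In tubular coordinates, we therefore find
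\[\int_\Omega\A'\cdot\mathbf j\,\dd x=\Re\big\langle(X+\xi_0-\tau)\psi_1,\tau\psi_1\big\rangle_0+\OO(\hbar)\,.\]
The first factor is bounded in $L^2$ and is supported in $\{\tau\leq\hbar^{-1/2}\}$. We may thus replace the second factor by $\tau u\otimes f$, with an error $\OO(\hbar^{1/2})$. We then move $X+\xi_0-\tau$ to the right and use $\|Xf\|\leq C\hbar$. With \eqref{eq.moments}, we obtain
\[-2\int_\Omega\A'\cdot\mathbf j\,\dd x=2\int_0^\infty\tau(\tau-\xi_0)u^2\dd\tau+\OO(\hbar^{\frac12})=\Theta_0+\OO(B^{-\frac1{12}})\,.\]
Together with \eqref{eq.half}, this is the announced estimate. Since $\Theta_0>\frac12$, the continuous function $\mathsf E$ has positive one-sided derivatives for large $B$. It is thus strictly increasing there.\qed

\appendix
\section{Computation of $V_1$}\label{sec.app}

By the proof of Proposition \ref{prop.formal}, $b_{j,1}=\langle F,uv_j\rangle$, where $F$ is the error in \eqref{eq.induction} for $k=1$:
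\[F=\Big(\fn_3-(\fn_2-b_{j,0})R\fn_1+\fn_1(R\fn_1)^2\Big)(uv_j)+\frac1{2i}\{\fn_1,uv_j\}\,.\]
The term containing $\fn_2-b_{j,0}$, the Poisson bracket and the term of $\fn_3$ containing $\fX'$ are orthogonal to $u$. Moreover, $\int uu'=-\frac12u(0)^2$ and
\[2\tau(\xi_0-\tau)^2+\tau^2(\xi_0-\tau)=(\tau-\xi_0)^3-\xi_0^2(\tau-\xi_0)\,.\]
Hence \eqref{eq.moments}, \eqref{eq.nk} and \eqref{eq.pert} give
\begin{equation}\label{eq.bj1}
b_{j,1}=-\frac{u(0)^2}6(2\kappa_\perp+3\kappa_\parallel)+\frac{\mu'''(\xi_0)}6\langle\fX^3v_j,v_j\rangle\,.
\end{equation}

We evaluate the last term for $j=1$ on $\mathcal C$. Let $v$ be the real normalized ground state of $D^2+q^2$, with $q=\zeta_0-x^2/2$. We write $\langle\cdot\rangle$ for averages in the state $v$. Since $\nu_1'(\zeta_0)=0$, we have $\langle q\rangle=0$. With $U=q^2-\Tm$, the equation $v''=Uv$ implies that $(v^2)'''=4U(v^2)'+2U'v^2$. Thus, for every polynomial $P$,
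\[\langle4P'U+2PU'-P'''\rangle=0\,.\]
We take $P=x$, then $P=x^3$, and substitute $x^2=2(\zeta_0-q)$. This gives
\[\langle q^2\rangle=\frac{\Tm}3\,,\qquad\langle q^3\rangle=-\frac{\vartheta+9}{60}\,.\]
Integrating by parts, we get $\langle D^2q\rangle=\langle qD^2\rangle=-\langle q^3\rangle$ and $\langle DqD\rangle=-\langle q^3\rangle-\frac12$. These three averages add up to $(\vartheta-1)/20$.

In the cube of the expression of $\fX$ in \eqref{eq.Mont}, the terms of odd degree in $D$ have total average zero, because $v$ is real. Since $(K/(\alpha_0E))^{3/2}=\beta/(\alpha_0E)$, we find
\[\langle\fX^3v_1,v_1\rangle\big|_{\mathcal C}=\frac{\beta\cos\phi}{\alpha_0E}\Big(\alpha_0\frac{\vartheta-1}{20}\sin^2\phi-\frac{\vartheta+9}{60}\cos^2\phi\Big)\,.\]
With $\beta\cos\phi=\kappa_\parallel$ and \eqref{eq.bj1}, this proves that $b_{1,1}|_{\mathcal C}$ is given by \eqref{eq.V1}.

\end{document}
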